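# A short proof of Zimmer's conjecture for SL(m, ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Brown, Fisher and Hurtado that finite-index subgroups of SL(m, ℤ) act through finite groups on closed manifolds of dimension at most m−2, or at most m−1 if a volume form is preserved. The proof works for C¹ actions. It does not use Ratner's theorems, entropy theory, cocycle superrigidity or strong property (T), and no escape of mass occurs. The main step is a doubling argument that produces a finite orbit.

## 1. Introduction

**Theorem 1.** *Let $\Gamma$ be a finite-index subgroup of $\mathrm{SL}(m,\mathbb Z)$, let $M$ be a closed manifold of dimension $d$, and let $\alpha\colon\Gamma\to\mathrm{Diff}^1(M)$ be a homomorphism. Suppose that either*

*(a) $d\le m-2$, or*

*(b) $m\ge3$, $d\le m-1$, and $\alpha$ preserves a volume form or, more generally, a Borel probability measure giving positive mass to every component of $M$.*

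*Then $\alpha(\Gamma)$ is finite.*

This contains Theorem A of [BFH20]. It also gives Theorem B there, on uniform subexponential growth of derivatives, since a finite group has bounded derivatives.

### Previous proofs

Brown, Fisher and Hurtado [BFH20] proved the conjecture for $C^2$ actions of these groups, building on their cocompact case [BFH22]. They later treated all non-uniform lattices [BFH26]. Their proof first bounds derivatives at every point and for every group element. This uses Ratner's theorems, quantitative non-divergence, estimates in the cusp, the entropy argument of Brown, Rodriguez Hertz and Wang [BRHW], and Zimmer's cocycle superrigidity. It then applies de la Salle's strong property (T) for non-uniform lattices.

Brown, Damjanović and Zhang [BDZ] extended the result to $C^1$ actions. They keep this scheme, and use the Avila–Viana invariance principle and the Hilbert–Smith theorem for Hölder actions.

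Recently Lee and Miller [LM], inspired by work of Rodriguez Hertz and Wang on analytic actions [RHW], found a route that avoids strong property (T). They show that a measure-preserving $C^r$ action of a Kazhdan group with a measurable invariant Riemannian metric is isometric, provided $r\ge 10\lfloor d/4\rfloor+9$. Their proof uses quasi-invariant measures on diffeomorphism groups. Combined with [BRHW] and cocycle superrigidity, this gives Theorem 1 in that regularity. It applies to many more groups, but does not cover $C^2$ actions.

### What is new

The contribution here is the proof, which uses none of the results just listed. It has four steps.

1. In case (a), we construct an invariant probability measure (§4).
2. For an ergodic invariant measure $\mu$, we find a measurable invariant metric and show that vectors with finite orbit are dense in $L^2(\mu)$ (§5).
3. We deduce that $\mu$ is supported on a finite orbit (§6).
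4. We apply Thurston's stability theorem (§7).

Step 3 is the main new argument. It needs only ordinary property (T) and one derivative. It addresses the profinite case of the old problem of showing that the compact group in Zimmer's discrete spectrum theorem is a Lie group; see [FS, §2]. Because of Step 3, we need estimates only almost everywhere, and only for measures that project to Haar measure. This is why the cusp causes no difficulty.

The second simplification is a single rounding lemma (§3). Through two counting arguments, it gives both the invariant measure and the density statement.

Several ideas are borrowed. The use of a diagonal element that kills all Lyapunov functionals is due to Hurtado; see [BDZ]. Lemma 4 is a case of the invariance principle of Ledrappier and Avila–Viana [Le, AV], as applied in [BDZ]. We prove it directly, by a large deviation estimate in the spirit of [CE]. Deriving measurable metrics and discrete spectrum from property (T), and concluding from a finite orbit by Thurston stability, go back to Zimmer [Z2, Z3]. Step 3 is a measurable analogue of the "no small subgroups" arguments for differentiable actions [BM]. Property (T) is also applied to rescaled local objects, in a different way, in [LM].

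## 2. Classical tools and notation

The case $d=0$ is trivial, so assume $d\ge1$ and $m\ge3$. Passing to a finite-index subgroup and treating each component separately, we assume that $\Gamma$ is torsion-free and $M$ is connected.

Fix a smooth embedding $M\subset\mathbb R^N$ and the induced Riemannian metric. Write $\gamma p$ for $\alpha(\gamma)(p)$. Let $G=\mathrm{SL}(m,\mathbb R)$, with the Hilbert–Schmidt norm. Let $A\cong\mathbb R^{m-1}$ be its positive diagonal subgroup, and let $e_{ij}(t)$ denote the elementary matrices. Constants $C$ may change from line to line.

Besides textbook material, we use Oseledets' theorem, stated below, and the following five facts.

**(F1) Property (T)** [BHV]. Every finite-index subgroup of $\mathrm{SL}(m,\mathbb Z)$ is finitely generated and has finite abelianization. If vectors $W_j$ in a unitary representation of such a group satisfy $\|\gamma W_j-W_j\|\to0$ for every $\gamma$, then their distance to the space of invariant vectors tends to $0$.

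**(F2) Decay of matrix coefficients** [Z1, Ch. 2], [HT, Ch. V], [Oh]. Consider a unitary representation of $G$ without nonzero invariant vectors. It has no nonzero $A$-invariant vectors (Moore). Moreover, for $a_0=\mathrm{diag}(e,1,\dots,1,e^{-1})$, its $\mathrm{SO}(m)$-fixed vectors satisfy
$$|\langle a_0^nv,w\rangle|\le Ce^{-\kappa n}\|v\|\|w\|\qquad(n\ge0),$$
where $C,\kappa>0$ depend only on $m$.

**(F3) Word length** [LMR]. The word length of $\gamma\in\Gamma$ is at most $C(1+\log\|\gamma\|)$.

**(F4) Congruence subgroups** [Me, BLS]. For every integer $q\ge1$, the normal closure of $e_{13}(q)$ in $\mathrm{SL}(m,\mathbb Z)$ has finite index.

**(F5) Thurston stability** [Th]. A nontrivial finitely generated group of germs of $C^1$ diffeomorphisms of $(\mathbb R^d,0)$, all with derivative the identity at $0$, has a nonzero homomorphism to $\mathbb R$.

We record a well-known consequence of (F4).

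**Lemma 2.** *Every finite-dimensional unitary representation of a finite-index subgroup of $\mathrm{SL}(m,\mathbb Z)$ has finite image.*

*Proof.* By inducing, we may assume that the group is $\mathrm{SL}(m,\mathbb Z)$. The element $e_{13}(1)$ is the commutator of $e_{12}(1)$ and $e_{23}(1)$ and commutes with both. So it has determinant $1$ on each of its eigenspaces, and its eigenvalues are roots of unity. Hence some $e_{13}(q)$ acts trivially, and (F4) applies. ∎

### The suspension

Let $X=G/\Gamma$, with its invariant probability measure $dx$. Let $s\colon X\to G$ be a Borel section that picks an element of least norm in each coset. It is bounded on compact sets.

The function $\log\|s\|$ lies in $L^q(X)$ for all $q<\infty$. Indeed, finitely many translates of a Siegel set cover $X$. On a Siegel set, $\log\|g\|$ grows at most linearly in the logarithmic diagonal coordinates, while the Haar density decays exponentially.

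If $\gamma\in\Gamma\setminus\{1\}$, then $\gamma\notin\mathrm{SO}(m)$, so $\|\gamma\|>\|1\|$. Thus $\|g\gamma\|=\|g\|$ defines a proper analytic subset of $G$, and the element of least norm is unique for almost every coset. Consequently the cocycle
$$\beta(g,x)=s(gx)^{-1}g\,s(x)\in\Gamma$$
satisfies $\beta(w,x)=1$ for all $w\in\mathrm{SO}(m)$ and almost every $x$.

Let $Z$ be the quotient of $G\times M$ by the relation $(g\gamma,p)\sim(g,\gamma p)$. The group $G$ acts continuously on $Z$ from the left, and the projection $Z\to X$ is proper. In the Borel coordinates $(x,p)\mapsto[s(x),p]$, the action is
$$g(x,p)=(gx,\beta(g,x)p).$$
Put $D(g,(x,p))=D_p\beta(g,x)$. Since $\|s(gx)\|\le\|g\|\|s(x)\|$, (F3) and the chain rule give
$$\sup_{p\in M}\log\|D(g,(x,p))^{\pm1}\|\le C\big(1+\log\|g\|+\log\|s(x)\|\big).\tag{1}$$

Call a probability measure on $Z$ *admissible* if it projects to $dx$. By (1), the following applies.

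**Oseledets' theorem** [BRH, Theorem 2.4]. *Let $\nu$ be admissible, $A$-invariant and $A$-ergodic. There are linear functionals $\chi_1,\dots,\chi_d$ on $A$ such that, for each $a\in A$, the Lyapunov exponents of $D(a^n,z)$ are $\chi_1(a),\dots,\chi_d(a)$ for $\nu$-almost every $z$.*

The reference is stated for a lattice in $A$. By (1), bounded elements of $A$ do not affect growth rates. So the exponents of the lattice are $A$-invariant, hence constant, and they extend linearly to $A$.

Let $\nu$ be admissible and invariant under $a\in A$. We call $a$ *neutral* for $\nu$ if
$$\tfrac1n\log\|D(a^n,z)^{\pm1}\|\to0\quad\text{as }n\to\infty,\text{ for }\nu\text{-almost every }z.$$
In the setting of Oseledets' theorem, every element of $\bigcap_i\ker\chi_i$ is neutral.

## 3. The rounding lemma

**Lemma 3.** *Let $a$ be neutral for $\nu$, and put $\gamma_n(x)=\beta(a^n,x)$. For every $\varepsilon>0$ there are Borel maps $c_n\colon M\to M$, taking $O(e^{\varepsilon n})$ values, such that*
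$$\max_{0\le k\le n}\operatorname{dist}\big(\gamma_k(x)p,\ \gamma_k(x)c_n(p)\big)\to0\quad\text{in }\nu\text{-measure}.$$

*Proof.* Put $\sigma=\varepsilon/(2d)$. Let $c_n(p)$ be a point nearest to $p$ in an $e^{-2\sigma n}$-dense set of cardinality $O(e^{\varepsilon n})$. For an integer $T\ge1$ and $\delta\ge0$, define
$$h_{T,\delta}(x,p)=\max_{0\le i\le T}\ \max_{\operatorname{dist}(p,q)\le\delta}\log\|D_q\gamma_i(x)\|\ \ge0.$$

By (1) and the chain rule, $h_{T,\delta}/T$ is bounded in $L^2(\nu)$, uniformly in $T$ and $\delta$. By neutrality, $h_{T,0}/T\to0$ almost everywhere, and hence in $L^1$. Given $\eta>0$, we can therefore choose $T$, and then $\delta>0$ by dominated convergence, so that $h=h_{T,\delta}$ satisfies $\int h\,d\nu<\eta T$.

Put $H_n(z)=\sum_{0\le j\le n/T}h(a^{jT}z)$. Markov's inequality gives
$$\nu(H_n>\sigma n)\le2\eta/\sigma\qquad(n\ge T).$$

Suppose that $H_n(z)\le\sigma n$ at $z=(x,p)$, and that $e^{-\sigma n}\le\delta$. Follow the images of $p$ and $c_n(p)$. If they are within $\delta$ at time $jT$, then during the next $T$ steps their distance grows by a factor of at most $\exp h(a^{jT}z)$. By induction on $j$, their distance up to time $n$ is at most
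$$e^{-2\sigma n+H_n(z)}\le e^{-\sigma n}.$$
Since $\eta$ is arbitrary, the lemma follows. ∎

## 4. An invariant measure

**Lemma 4.** *Let $a$ be neutral for $\nu$, and suppose that $u_t=e_{ij}(t)$ satisfies $au_ta^{-1}=u_{2t}$. Then $\nu$ is invariant under every $u_t$.*

*Proof.* Fix $r\in\mathbb R$ and a real function $\psi\in C_c(Z)$ with $|\psi|\le\frac12$. Put
$$f=\psi\circ u_r-\psi,\qquad f_n=\frac1n\sum_{k=0}^{n-1}f\circ a^k .$$
We must show that $\int f\,d\nu=0$. Since $\int f\,d\nu=\int f_n\,d\nu$ and $|f_n|\le1$, it suffices to show that $f_n\to0$ in $\nu$-measure. Fix $\eta>0$.

*Large deviations.* We claim that there are $C,c>0$ such that, for every $z\in Z$ and every $n\ge1$,
$$\operatorname{Leb}\{t\in[0,1):|f_n(u_tz)|>4\eta\}\le Ce^{-cn}.\tag{2}$$

The function $f$ is uniformly continuous along $u$-orbits. Its integral over any $u$-orbit segment has absolute value at most $|r|$. So we can choose an integer $L\ge1$ such that $f$ varies by at most $\eta$ on segments of length $2^{-L}$, and has average of absolute value at most $\eta$ on segments of length $2^L$.

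Let $\mathbb E_l$ denote averaging over the dyadic intervals of length $2^{-l}$ in $[0,1)$. For $k\ge L$ put
$$F_k(t)=f(a^ku_tz)=f(u_{2^kt}a^kz),\qquad Y_k=\mathbb E_{k+L}F_k-\mathbb E_{k-L}F_k .$$
The choice of $L$ gives $|F_k-Y_k|\le2\eta$. As $k$ runs through one residue class modulo $2L$, the $Y_k$ form a martingale difference sequence bounded by $2$.

Suppose that $n\ge L/\eta$ and $|f_n(u_tz)|>4\eta$. Then $|\sum_{L\le k<n}Y_k(t)|>\eta n$. So the sum over some residue class exceeds $\eta n/(2L)$ in absolute value. By Azuma's inequality, the set of such $t$ has measure at most $4L\exp(-\eta^2n/(32L^2))$. This proves (2).

*A union bound.* Let $\Omega\subset G$ be compact, let $q\in M$, and put
$$B=\{g\in\Omega:|f_n([g,q])|>4\eta\}.$$
Invariance of Haar measure, Fubini's theorem and (2) give
$$\operatorname{vol}(B)=\int_G\operatorname{Leb}\{t\in[0,1):u_tg\in B\}\,dg\le Ce^{-cn}\operatorname{vol}(u_{[-1,0]}\Omega).$$

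Take $c_n$ from Lemma 3 with $\varepsilon=c/2$, and sum this bound over $q\in c_n(M)$. The set of $x$ such that $s(x)\in\Omega$ and $|f_n(x,q)|>4\eta$ for some $q\in c_n(M)$ then has measure $O(e^{-cn/2})$. Since $\Omega$ is arbitrary and $\nu$ is admissible,
$$\nu\{(x,p):|f_n(x,c_n(p))|>4\eta\}\to0.$$

Finally, the functions $f(x,\cdot)$ on $M$, for $x\in X$, are equicontinuous, because $f$ has compact support and $s$ is bounded on compact sets. So Lemma 3 gives $f_n(x,p)-f_n(x,c_n(p))\to0$ in measure. Therefore $\nu(|f_n|>5\eta)\to0$. ∎

**Proposition 5.** *If $d\le m-2$, then $\Gamma$ preserves a probability measure on $M$.*

*Proof.* The admissible measures form a nonempty compact convex set on which $A$ acts. By the Markov–Kakutani and Krein–Milman theorems, the $A$-invariant ones have an extreme point $\nu$. This measure is $A$-ergodic: since $dx$ is $A$-ergodic by (F2), the normalized restriction of $\nu$ to an invariant set of positive measure is again admissible.

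As $\dim A>d$, there is an element $b=\mathrm{diag}(b_1,\dots,b_m)\ne1$ in $\bigcap_i\ker\chi_i$. If $b_i\ne b_j$, some real power $a$ of $b$ satisfies $a\,e_{ij}(t)\,a^{-1}=e_{ij}(2t)$. By Lemma 4, $\nu$ is invariant under $e_{ij}(\mathbb R)$.

If $i\ne j$ and $b_i=b_j$, choose $l$ with $b_l\ne b_i$ and use $e_{ij}(t)=[e_{il}(t),e_{lj}(1)]$. Thus $\nu$ is invariant under all elementary matrices, and hence under $G$.

The lift of $\nu$ to $G\times M$ is a left-invariant Radon measure, so it has the form $dg\times\mu$. It is also invariant under $(g,p)\mapsto(g\gamma^{-1},\gamma p)$. Since $G$ is unimodular, the finite nonzero measure $\mu$ is $\Gamma$-invariant. ∎

## 5. The structure of invariant measures

In both cases of Theorem 1 we now have $d<m$ and a $\Gamma$-invariant probability measure on $M$. Fix an ergodic one, $\mu$. Then $\nu=dx\times\mu$ is $G$-invariant and $G$-ergodic. By (F2) it is $A$-ergodic.

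**Lemma 6.** *Every $a\in A$ is neutral for $\nu$.*

*Proof.* Let $w\in\mathrm{SO}(m)$ be a signed permutation matrix. Since $\beta(w,\cdot)=1$ almost everywhere,
$$D(wa^nw^{-1},wz)=D(a^n,z)$$
almost everywhere. So, for every $a$, the lists $(\chi_i(waw^{-1}))_i$ and $(\chi_i(a))_i$ agree up to order. A real vector space is not a finite union of proper subspaces. Hence the set $\{\chi_1,\dots,\chi_d\}$ is invariant under permutations of the diagonal coordinates.

A nonzero functional on $\{t\in\mathbb R^m:\sum t_l=0\}$ is uniquely of the form $\sum\lambda_lt_l$ with $\sum\lambda_l=0$. The vector $(\lambda_l)$ is nonconstant, so it has at least $m$ distinct permutations. As $d<m$, every $\chi_i$ vanishes. ∎

In the rest of this section, $\gamma_n(x)=\beta(a_0^n,x)$, with $a_0$ as in (F2). Let $(\pi,H)$ be a separable unitary representation of $\Gamma$ without nonzero invariant vectors. Then
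$$\Big|\int_X\langle\pi(\gamma_n(x))v,w\rangle\,dx\Big|\le Ce^{-\kappa n}\|v\|\|w\|\qquad(v,w\in H).\tag{3}$$
To see this, consider the induced representation on $L^2(X;H)$, given by $(gF)(gx)=\pi(\beta(g,x))F(x)$. It has no nonzero $G$-invariant vectors, and constant functions are $\mathrm{SO}(m)$-fixed. Apply (F2) to the constant functions $v$ and $w$.

**Lemma 7.** *There is a measurable family of inner products on the spaces $T_pM$, defined $\mu$-almost everywhere, that is invariant under $\Gamma$.*

*Proof.* Let $\mathcal F$ be the bundle of frames, that is, of linear isomorphisms $b\colon\mathbb R^d\to T_pM$. The measure $\mu$ on the base and the Haar measure $|\det b|^{-d}db$ on the fibres define a $\Gamma$-invariant measure $\Lambda$ on $\mathcal F$. The sets
$$B_R=\{b:\|b\|\le R,\ \|b^{-1}\|\le R\}$$
satisfy $\Lambda(B_R)\le CR^{2d^2}$.

Fix $0<\varepsilon<\kappa/d^2$. Since $a_0$ is neutral,
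$$\int_X\Lambda\big(\gamma_n(x)B_2\cap B_{e^{\varepsilon n}}\big)\,dx\to\Lambda(B_2)>0.$$
If $L^2(\mathcal F,\Lambda)$ had no nonzero invariant vector, (3) would bound the left side by $Ce^{-\kappa n+\varepsilon d^2n}$, which tends to $0$. So there is an invariant unit vector $F$. By ergodicity, $|F|^2$ has integral $1$ on almost every fibre. It therefore defines an equivariant family of probability measures $\rho_p$ on the frames at $p$.

Define the equivariant measurable family of sets
$$U_p=\Big\{v\in T_pM:\ \rho_p\{b:|b^{-1}v|\le1\}\ge\tfrac12\Big\}.$$
If $\rho_p(B_R)>\frac12$, then $U_p$ contains the ball of radius $1/R$ and lies in the closed ball of radius $R$. Hence
$$(\xi,\zeta)\mapsto\frac1{\operatorname{Leb}(U_p)}\int_{U_p}\xi(v)\zeta(v)\,dv$$
is an invariant family of inner products on the spaces $T_p^*M$. Take the dual inner products. (A similar averaging over bounded sets appears in [LM].) ∎

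**Lemma 8.** *Vectors with finite $\Gamma$-orbit are dense in $L^2(\mu)$.*

*Proof.* Let $H$ be the orthogonal complement of all finite-dimensional invariant subspaces. By Lemma 2, it suffices to show that $H=0$.

The representation $H\otimes\overline H$ has no nonzero invariant vector. Such a vector would be a Hilbert–Schmidt operator $T$ commuting with $\Gamma$, and $T^*T$ would have a nonzero finite-dimensional invariant eigenspace. Applying (3) to $\xi\otimes\bar\xi$ and $f\otimes\bar f$ gives
$$\int_X|\langle f\circ\gamma_n(x),\xi\rangle|^2dx\le Ce^{-\kappa n}\|f\|^2\|\xi\|^2\qquad(f,\xi\in H).$$
Projecting $\xi$ to $H$ shows that this holds for all $\xi\in L^2(\mu)$.

Take $c_n$ from Lemma 3 with $\varepsilon=\kappa/2$. Let $Q_n$ be the orthogonal projection onto the functions that factor through $c_n$. Its rank is $O(e^{\kappa n/2})$. Summing over an orthonormal basis of its range gives
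$$\int_X\|Q_n(f\circ\gamma_n(x))\|^2dx\to0\qquad(f\in H).$$

On the other hand, for continuous $f$, Lemma 3 gives
$$\int_X\|(1-Q_n)(f\circ\gamma_n(x))\|^2dx\le\int_Z|f(\gamma_n(x)p)-f(\gamma_n(x)c_n(p))|^2d\nu\to0.$$
By density, the left side tends to $0$ for every $f\in L^2(\mu)$. For $f\in H$, adding the two limits yields $\|f\|^2=0$. ∎

## 6. The doubling argument

**Proposition 9.** *The measure $\mu$ has finite support.*

We use only property (T) and the conclusions of Lemmas 7 and 8. The idea is to parametrize $(M,\mu)$ by a profinite group. Property (T) forces the displacement caused by a small element $h$ to be, after rescaling, nearly an invariant vector field. Then $h^2$ moves points twice as far as $h$. This is impossible if $h$ has nearly the largest displacement in a subgroup.

*Proof.* **Step 1: a profinite parametrization.** Let $\Gamma_j$ be the intersection of all subgroups of $\Gamma$ of index at most $j$. These are decreasing normal subgroups of finite index. Let $K=\varprojlim\Gamma/\Gamma_j$, with Haar probability measure $dk$, and let $K_j$ be the kernel of $K\to\Gamma/\Gamma_j$. The image of $\Gamma$ in $K$ is dense, so $\Gamma$ acts ergodically on $K$ by left translations.

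We construct a measurable map $\varphi\colon K\to M$ such that
$$\varphi_*(dk)=\mu,\qquad\varphi(\gamma k)=\gamma\varphi(k)\ \text{ almost everywhere}.\tag{4}$$

By ergodicity, the $\Gamma_j$-invariant subsets of $M$ are, modulo null sets, the unions of cells of a finite partition. The group $\Gamma/\Gamma_j$ permutes the cells transitively. Let $b_j(p)\in\mathbb R^N$ be the $\mu$-barycentre of the cell containing $p$. By Lemma 8, $b_j$ converges in $L^2(\mu;\mathbb R^N)$ to the map $p\mapsto p$.

Choose nested cells $P_1\supset P_2\supset\cdots$, one from each partition. Let $\varphi_j(k)$ be the barycentre of the cell $kP_j$. This cell is uniformly distributed, so $(\varphi_i,\varphi_j)$ has the same law as $(b_i,b_j)$. Hence $\varphi_j$ converges in $L^2(K;\mathbb R^N)$ to some $\varphi$.

Similarly, $(\varphi_j(k),\varphi_j(\gamma k))$ has the law of $(b_j(p),b_j(\gamma p))$. In the limit, $(\varphi(k),\varphi(\gamma k))$ has the law of $(p,\gamma p)$. This proves (4).

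**Step 2: displacement fields.** Write $|\cdot|_*$ for the invariant norm of Lemma 7 and $|\cdot|$ for the Euclidean norm. They are equivalent on each tangent space. No uniformity in this equivalence will be needed.

Let $\mathcal H$ be the Hilbert space of measurable fields $W(k)\in T_{\varphi(k)}M$ with
$$\|W\|^2=\int_K|W(k)|_*^2\,dk<\infty .$$
The formula $(\gamma W)(\gamma k)=D_{\varphi(k)}\gamma\,W(k)$ defines an orthogonal representation of $\Gamma$. By ergodicity, the pointwise inner product of two invariant fields is constant. So invariant fields have constant length, and they form a space of dimension at most $d$.

For $p,q\in M$, let $\Delta(p,q)$ be the Euclidean orthogonal projection of $q-p$ to $T_pM$. As $|q-p|\to0$, uniformly in $p$ and for each fixed $\gamma$,
$$\Delta(p,q)=q-p+o(|q-p|),\qquad \Delta(\gamma p,\gamma q)=D_p\gamma\,\Delta(p,q)+o(|\Delta(p,q)|).\tag{5}$$
For $h\in K$ put
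$$\delta_h(k)=\varphi(kh)-\varphi(k),\qquad v_h(k)=\Delta(\varphi(k),\varphi(kh)).$$
Continuity of translation in $L^2(K;\mathbb R^N)$ gives
$$\sup_{h\in K_j}\int_K|\delta_h(k)|^2\,dk\to0\qquad(j\to\infty).\tag{6}$$

We truncate tangent vectors by $\tau(v)=v/\max(1,|v|_*)$. This map commutes with the action of $\Gamma$. The triangle inequality gives
$$|\tau(v+w)-\tau(v)|_*\le\frac{2|w|_*}{\max(1,|v|_*)}.\tag{7}$$
Thus a small relative error gives a small error after truncation, whatever the scale.

**Step 3: choice of scale.** Suppose that $\mu$ does not have finite support. Then, for each $j$, the map $\varphi$ does not factor through the finite set $K/K_j$ modulo null sets. By Fubini's theorem, some $h\in K_j$ has $\delta_h\ne0$ on a set of positive measure. That set is $\Gamma$-invariant by (4), so it has full measure. For large $j$, (5) and (6) then show that $v_h\ne0$ on a set of measure greater than $\frac12$.

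For these $j$, consider
$$S_j(r)=\sup_{h\in K_j}\|\tau(v_h/r)\|\qquad(r>0).$$
This function has three properties.

- It exceeds $\frac12$ for small $r$, by the preceding paragraph.
- It tends to $0$ as $r\to\infty$. This follows from dominated convergence, since $|v_h|\le\operatorname{diam}M$ for all $h$.
- It is continuous, since $S_j(r')\le S_j(r)\le(r'/r)S_j(r')$ for $r<r'$.

So we can choose $r_j>0$ and $h_j\in K_j$ such that
$$S_j(r_j)=\tfrac13,\qquad W_j:=\tau(v_{h_j}/r_j)\ \text{ satisfies }\ \|W_j\|\to\tfrac13.\tag{8}$$

**Step 4: convergence to an invariant field.** By (6), after passing to a subsequence, $\delta_{h_j}\to0$ almost everywhere. For each $\gamma$, equations (4), (5) and (7) then give
$$\big|W_j(\gamma k)-D_{\varphi(k)}\gamma\,W_j(k)\big|_*\to0\quad\text{for almost every }k.$$
These quantities are at most $2$, so $\|\gamma W_j-W_j\|\to0$.

By property (T), the distance from $W_j$ to the space of invariant fields tends to $0$. That space is finite-dimensional. Along a further subsequence, $W_j$ therefore converges to an invariant field $V$, both in $\mathcal H$ and almost everywhere. By (8), $|V(k)|_*=\frac13$ almost everywhere.

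If $|\tau(v)|_*<1$, then $\tau(v)=v$. Hence $v_{h_j}/r_j\to V$ almost everywhere. Regarding $V$ as a map to $\mathbb R^N$ and using (5), we obtain
$$\delta_{h_j}/r_j\to V\quad\text{almost everywhere}.\tag{9}$$

**Step 5: doubling.** We have the exact identity
$$\delta_{h_j^2}(k)=\delta_{h_j}(k)+\delta_{h_j}(kh_j).$$
Right translations preserve $dk$, so (9) gives $\delta_{h_j}(kh_j)/r_j-V(kh_j)\to0$ in measure. Since $h_j\to1$, Lusin's theorem gives $V(kh_j)\to V(k)$ in measure. Therefore $\delta_{h_j^2}/r_j\to2V$ in measure, and almost everywhere along a subsequence.

Projecting to $T_{\varphi(k)}M$ gives $v_{h_j^2}/r_j\to2V$ almost everywhere. By dominated convergence,
$$\|\tau(v_{h_j^2}/r_j)\|\to\tfrac23.$$
But $h_j^2\in K_j$, so these norms are at most $S_j(r_j)=\frac13$. This is a contradiction. ∎

## 7. Proof of Theorem 1

By Proposition 9, there is a point $p$ with $\mu(\{p\})>0$ whose stabilizer $\Gamma_p$ has finite index. By Lemma 7, the derivative action of $\Gamma_p$ on $T_pM$ preserves an inner product. By Lemma 2, this action has finite image. Its kernel $\Gamma'$ therefore has finite index in $\Gamma$.

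Consider the set
$$\{q\in M:\ \gamma q=q\ \text{ and }\ D_q\gamma=\mathrm{Id}\ \text{ for all }\gamma\in\Gamma'\}.$$
It is closed and contains $p$. At any of its points, the germs of $\Gamma'$ form a finitely generated group with finite abelianization, by (F1). By (F5), this group of germs is trivial. So a finite generating set of $\Gamma'$, and hence all of $\Gamma'$, fixes a neighbourhood of the point. The set is therefore open.

Since $M$ is connected, $\Gamma'$ acts trivially. Hence $\alpha(\Gamma)$ is finite. ∎
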